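\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={17cm,24cm}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\pr}{\preccurlyeq}
\newcommand{\vs}{\varsigma}

\title{Non-uniqueness of finite-energy solutions of the unforced two-dimensional incompressible Navier--Stokes equations with freely transported viscosity coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
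\maketitle

\begin{abstract}
We prove that finite-energy solutions of the two-dimensional incompressible Navier--Stokes equations with freely transported viscosity coefficient are not unique. There is no external force and no boundary. The viscosity is bounded from above and below, the initial data are smooth outside one point, and the initial energy is arbitrarily small. A continuum of global solutions issues from the same data, and each of them satisfies the energy equality.

The initial viscosity consists of concentric, finely laminated rings which shrink to the origin. Each ring amplifies a small deformation by a layer buckling instability and passes the result to the next larger ring. The main point is that this amplification can be made arbitrarily large at a fixed viscosity contrast.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with uniqueness for a plane incompressible fluid of constant density whose viscosity is carried by the flow. The equations are
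\begin{equation}\label{NS}
\begin{cases}
\partial_t\mu+u\cdot\nabla\mu=0,\qquad (t,x)\in(0,\infty)\times\R^2,\\
\partial_tu+u\cdot\nabla u-\dv(\mu Su)+\nabla\pi=0,\\
\dv u=0,
\end{cases}
\end{equation}
where $u$ is the velocity, $\mu$ the viscosity, $\pi$ the pressure and $Su=2Du=\nabla u+(\nabla u)^T$. A \emph{finite-energy solution} is a distributional solution with $\mu,1/\mu\in L^\infty$, $\mu>0$ and $u\in L^\infty_tL^2\cap L^2_t\dot H^1$. The construction of P.-L. Lions \cite[Chapter 2]{Lions} gives a global one for all data in this class. In two dimensions $\partial_tu\in L^2_{\rm loc}H^{-1}$, so every such solution satisfies $u\in C_tL^2$ and
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+\int_0^t\!\!\int_{\R^2}\mu|Su|^2\,dx\,dt'=\|u_0\|_{L^2}^2 .
\end{equation}
We show that the data nevertheless do not determine the solution.

\subsection{The viscous stress tensor}

What is known about uniqueness depends on the structure of $\mu Su$.

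\medskip\noindent\textbf{Constant viscosity.}
Finite-energy solutions are then unique \cite{Lady}. Hao, Shao, Wei and Zhang \cite{HSWZ} proved that this remains true, for $u_0\in L^2(\R^2)$, if the fluid has a variable density which is merely bounded from above and below.

\medskip\noindent\textbf{Small variation.}
When $\mu$ is close to a constant, Desjardins \cite{Des} obtained additional regularity of weak solutions; see \cite{PW} for a recent extension. Global uniqueness holds under further regularity of $\mu_0$, for instance across an interface \cite{PZ,GG}.

\medskip\noindent\textbf{Large jumps.}
Liao and Zimmermann \cite{LZ} proved global well-posedness of \eqref{NS} for arbitrary contrast, provided that $\mu_0$ is regular along a vector field and $u_0\in H^1\cap\dot H^{-1}$ is small. Their work is the starting point of this paper. Its key observation is that the shear stress on an interface and the derivative of $u$ along it do not jump.

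\medskip\noindent\textbf{Rough viscosity.}
For general bounded $\mu_0$, uniqueness in two dimensions is listed as open in \cite{LZ} and in \cite{PW}, where it is stated for the density-dependent system of \cite{Lions}. The stationary examples of He and Liao \cite{HL}, based on the laminates of Astala, Faraco and Sz\'ekelyhidi \cite{AFS}, show that the strain can be unbounded. We use laminates which move with the fluid.

\subsubsection{Moving laminates}

A \emph{laminate} is a finite chain of \emph{nodes}. Each node consists of a matrix of constant viscosity $m$ and of parallel layers, of volume fraction $v$, filled with the next node. The last node is a pure fluid. The \emph{direction} of a node is that of the layers which it fills. In the positively oriented frame attached to this direction, we write the mean strain rate and one half of the mean deviatoric stress of the node as
$\left(\begin{smallmatrix}e&\gamma\\ \gamma&-e\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}p&\tau\\ \tau&-p\end{smallmatrix}\right)$.

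Let $\alpha$ be the angle from the direction of a node to that of the next one, whose quantities carry a prime. The extension rate and the shear stress are common to all layers, and the other two components are averaged:
\begin{equation}\label{lam}
\begin{aligned}
e\cos2\alpha+\gamma\sin2\alpha&=e',&\qquad \gamma\cos2\alpha-e\sin2\alpha&=(1-v)\tau'/m+v\gamma',\\
\tau\cos2\alpha-p\sin2\alpha&=\tau',& p\cos2\alpha+\tau\sin2\alpha&=(1-v)me'+vp'.
\end{aligned}
\end{equation}
The layers are material lines, so that
\begin{equation}\label{angle}
\tfrac{d}{dt}\cot\alpha=2e\cot\alpha+2\gamma,\qquad \tfrac d{dt}\log|\sin\alpha|=-(e+e').
\end{equation}
By \eqref{lam}, $(p,\tau)$ is obtained from $(e,\gamma)$ by a symmetric matrix lying between the harmonic and the arithmetic mean of the viscosities in the node. We may therefore write $(p,\gamma)=\mathsf M(e,\tau)$, with $\mathsf M$ depending smoothly on the angles. Let $q$ be the vector of all angles and set $Y=(p-e,\tau-\gamma)$ in the first node. In terms of $(e,\tau)$ in the first node,
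\begin{equation}\label{ode}
\dot q=\cB_e(q)e+\cB_\tau(q)\tau,\qquad Y=Y_e(q)e+Y_\tau(q)\tau .
\end{equation}

\subsubsection{Rings and the effective system}

A \emph{ring} is a laminate whose first node initially fills concentric layers, of volume fraction $\theta(|y|)$, in a fluid of viscosity $1$. The initial angles are constant. The \emph{effective system} is
\begin{equation}\label{eff}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=\dv\sigma,\qquad \dv u=0,
\end{equation}
coupled with \eqref{ode} along each trajectory $X(t,y)$. In the frame attached to $\nabla X\,y^\perp$, the matrix $Du$ has components $(e,\tau-\theta Y_2)$ and $\sigma$ has components $2\theta Y$. For several disjoint rings the stresses are added. A circular flow has $e=0$, whatever its speed. All points of a ring then follow the same orbit of $\cB_\tau$.

\subsection{Main result}

\begin{theorem}[Non-uniqueness for \eqref{NS}]\label{main}
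There is a constant $K>1$ with the following property. For every $\varepsilon_0>0$ there exist a function $\mu_0$ and a divergence-free vector field $u_0$, both smooth in $\R^2\setminus\{0\}$, such that
\[
K^{-1}\le\mu_0\le K,\qquad \mu_0=1\ \text{ and }\ u_0=0\ \text{ for }|x|\ge\varepsilon_0,\qquad \|u_0\|_{L^2}+\|u_0\|_{\dot H^{-1}}\le\varepsilon_0,
\]
and such that \eqref{NS} has a continuum of distinct global finite-energy solutions with initial data $(\mu_0,u_0)$. All of them satisfy \eqref{energy}.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] (Role of the viscosity.) The velocity $u_0$ is circular. For constant viscosity it generates a solution of the heat equation, which is the only finite-energy solution. By \cite{HSWZ}, a rough density alone cannot destroy uniqueness either.
\item[(ii)] (Small data.) The constant $K$ is independent of $\varepsilon_0$. Thus, unlike the theorem of \cite{LZ}, no uniqueness theorem for \eqref{NS} can rest only on bounds for $\mu_0$ and on smallness of $\|u_0\|_{L^2}$, $\|u_0\|_{\dot H^{-1}}$ and $\|\mu_0-1\|_{L^2}$.
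\item[(iii)] (What is not proved.) The contrast is large and $u_0\notin H^1$. We make no claim for small contrast, for smoother velocities, or for the system with non-constant density and $\mu=\mu(\rho)$.
\end{enumerate}
\end{remark}

Let us recall the closest results for constant viscosity. Albritton, Bru\'e and Colombo \cite{ABC}, building on Vishik \cite{Vishik} and on the programme of Jia and \v Sver\'ak \cite{JS}, obtained non-unique Leray solutions in three dimensions with a force. Unforced three-dimensional examples are given in \cite{HWY,HQSZ}. Non-uniqueness by a cascade which starts from infinitely small scales appears in the work of Palasek \cite{Pal} and of Coiculescu and Palasek \cite{CP}, and we borrow this general scheme. In these works the mechanism is inertial. In ours, inertia is a small perturbation and the instability lies in the viscous stress.

\subsection{Proof ideas}

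We place a ring at each radius $\rho_n$ of a rapidly decreasing sequence, and shear it by a weak vortex of size $\rho_n$ during a time of order $\rho_n^2$. The proof has three steps.
\begin{itemize}
\item \emph{Step I. A sensitive laminate.} Finite energy forces the total shear to tend to zero as $n\to\infty$. A tower of $2j$ alternately soft and stiff nodes turns a shear of size $j^{-4}$ into a stretching by a factor $\ee^{cj}$. At the end of the tower we put stiff layers under compression. They are unstable, by the internal buckling known from Biot's work \cite{Biot}. The gain is $\ee^{cKj}$, while all losses are $\ee^{Cj}$ with $C$ independent of $K$.
\item \emph{Step II. Transmission between scales.} A stress in the angular mode $4$, exerted by ring $n+1$, produces a potential flow at ring $n$. The attenuation is $(\rho_{n+1}/\rho_n)^4$.
\item \emph{Step III. The cascade.} The gain of Step I compensates this attenuation. A perturbation put in at depth $M$ therefore reaches the scale $1$ with a size independent of $M$.
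\end{itemize}
Finally each ring is replaced by a smooth oscillating viscosity, independently of $M$, and $M\to\infty$. For this we treat the fast variables as additional coordinates, as in nonlinear geometric optics \cite{JMR}, and we use reiterated homogenization \cite{AB}.

\medskip\noindent\textbf{Organization of the paper.}
Section \ref{sec:proofs} contains the three steps and the proof of Theorem \ref{main}. A weighted estimate for the Stokes system is proved in Appendix \ref{appA}, and the homogenization statement in Appendix \ref{appB}.

\medskip\noindent\textbf{Notation.}
We write $(r,\varphi)$ for polar coordinates, $z=x_1+ix_2$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Angular modes refer to components in the polar frame. A field is \emph{symmetric} if it is equivariant under the rotation by $\pi/2$, so that its modes are multiples of $4$. We denote by $\cS\sigma$ the solution of $\partial_tv-\Delta v+\nabla\pi=\dv\sigma$, $\dv v=0$, $v(0)=0$. The constants $c,C$ are absolute. Constants hidden in $\lesssim$ and $O(\cdot)$ may depend on the parameters $b$ and $K$ below, but not on $j,n,M$. They can be absorbed in $\ee^{j}$, since $j$ is chosen large after $b$ and $K$.

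\section{Proofs}\label{sec:proofs}

\subsection{Step I. A sensitive laminate}

Let $q_*(\xi)$ solve $dq/d\xi=\cB_\tau(q)$, and let $\Pi(\xi,\xi')$ be the propagator of the linearized equation. Define the $\R^2$-valued kernels
\[
G(\xi',\xi)=Y_e(q_*(\xi'))+\int_{\xi'}^{\xi}\partial_qY_\tau(q_*(s))\,\Pi(s,\xi')\,\cB_e(q_*(\xi'))\,ds,\qquad
H(\xi',\xi)=\int_{\xi'}^\xi G(s,\xi)\,ds .
\]
Linearize \eqref{ode} at $e=0$, $\tau=\dot{\bar\xi}$, $q=q_*(\bar\xi(t))$, without changing the initial state. A change of $\tau$ only reparametrizes the orbit, and hence
\begin{equation}\label{resp}
\int_0^t\delta Y\,dt'=\int_0^tG(\bar\xi(t'),\bar\xi(t))\,\delta e(t')\,dt'+Y_\tau(q_*(\bar\xi(t)))\int_0^t\delta\tau\,dt'.
\end{equation}

\begin{proposition}[Sensitive laminate]\label{P1}
There are absolute constants $c,C_0>0$ such that the following holds for all large $K$ and all integers $j\ge j(K)$. There exist a laminate with viscosities in $[K^{-1},K]$, numbers $0\le\xi_0<\xi_a<\xi_1\le j^{-4}$, an orbit $q_*$ defined within distance $\ee^{-C_0j}$ of $[\xi_0,\xi_1]$, and a function $0\le a(\xi)\le \ee^{C_0j}$, with the properties below. Here $\Gamma(\xi',\xi)=\exp\int_{\xi'}^\xi a$ and $\Gamma_*=\Gamma(\xi_0,\xi_1)$.
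\begin{enumerate}
\item[(i)] $\xi_1-\xi_0\ge\ee^{-j}$, $\ \xi_a-\xi_0\le\ee^{-cj}(\xi_1-\xi_0)$ and $\ \ee^{cKj}\le\Gamma(\xi_0,\xi_a)\le\Gamma_*\le\ee^{C_0Kj}$.
\item[(ii)] The coefficients of \eqref{ode}, the orbit $q_*$ and their derivatives up to order $8$ are bounded by $\ee^{C_0j}$. For $\xi'\le\xi+\ee^{-C_0j}$, the kernels $\Pi,G,H$ and their first two derivatives are bounded by $\ee^{C_0j}\Gamma(\xi',\xi)$.
\item[(iii)] $H_*:=|H(\xi_0,\xi_1)|\ge\ee^{-C_0j}\Gamma_*$, and $|H(\xi',\xi)|\le H_*$ for $\xi_0\le\xi'\le\xi\le\xi_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix absolute constants in the following order: $P_0$ large, $k$ large, $\eta$ small, $C_1$ large. The nodes are
\[
\mathsf N,\ \mathsf S_1,\ \mathsf T_1,\ \mathsf S_2,\ \dots,\ \mathsf T_{j-1},\ \mathsf S_j,\ \mathsf U,\ \mathsf V .
\]
The matrix viscosity is $1/k$ in the $\mathsf T_i$ and $1$ in $\mathsf N,\mathsf S_i,\mathsf U$. The node $\mathsf V$ is a pure fluid of viscosity $K$. All volume fractions equal $\eta$, except that $\mathsf U$ has fraction $\zeta=\ee^{-C_1j}$ in $\mathsf S_j$ and $\mathsf V$ has fraction $1/2$ in $\mathsf U$. The direction of $\mathsf U$ is that of $\mathsf S_j$. The other angles have cotangents $0.995$ (in $\mathsf N$), $P_0$ (in $\mathsf S_i$), $-P_0$ (in $\mathsf T_i$) and $Z(0)$ (in $\mathsf U$) at $\xi=0$. We impose $(e,\tau)=(0,1)$ in $\mathsf N$ for $0\le\xi\le\varepsilon:=j^{-4}$. In this proof a prime denotes $d/d\xi$.

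In every node before $\mathsf U$ the effective viscosity lies in $[1/k,2]$. For $\eta$ small, and whatever the angles, such a node therefore satisfies
\begin{equation}\label{dilute}
|p-me|+|\gamma-\tau/m|\le k^{-3}(|e|+|\tau|).
\end{equation}

\noindent\textbf{Step 1: Stretching.}
Write $(e,\tau)=(e_i,-\vs_ie_i)$ in $\mathsf S_i$ and $E_i(\xi)=\int_0^\xi e_i$. We prove by induction on $i$ that $e_i>0$ and $0\le\vs_i\le1/10$ on $[0,\varepsilon]$. By \eqref{lam} and \eqref{dilute}, $1/2\le e_1\le2$ and $0\le\vs_1\le1/100$.

Assume the claim up to level $i$. Let $P$ and $-Q$ be the cotangents in $\mathsf S_i$ and $\mathsf T_i$, and set $\bar\vs=\vs_i+2/P$. In this step the constants in $O(\cdot)$ and $C$ do not depend on $P_0,k$, and $o(1)$ is small when $P_0$ and $k$ are large. By \eqref{lam} and \eqref{dilute}, the node $\mathsf T_i$ has extension rate $e_i(1+O(1/P))$ and shear stress $-\tilde\tau$, where
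\[
\tilde\tau=e_i\bar\vs(1+o(1)),\qquad \tilde\tau\le e_i(\vs_i+3/P).
\]
Then \eqref{angle} gives
\[
P'=2e_iP(1+O(1/P)),\qquad Q'=2e_iQ(1+O(1/P))+2ke_i\bar\vs(1+o(1))+O(e_i).
\]
In particular $P\ge P_0\ee^{E_i}$ and $\int e_i/P\le1/P_0$. Integrating the equation for $Q/P$, we obtain
\begin{equation}\label{QP}
\frac QP=(1+o(1))\Bigl(1+2k\int_0^\xi\frac{e_i\bar\vs}{P}\Bigr),\qquad\text{so}\qquad \frac12\le\frac QP\le k .
\end{equation}
A second use of \eqref{lam} yields
\[
e_{i+1}=e_i(1+O(1/P))+\frac{2k}{Q}e_i\bar\vs(1+o(1)),\qquad 0\le\vs_{i+1}e_{i+1}\le\tilde\tau .
\]
Hence $e_i(1-C/P)\le e_{i+1}\le ke_i$ and $0\le\vs_{i+1}\le\vs_i+C/P$. Moreover, by the second identity in \eqref{angle},
\[
E_{i+1}-E_i=\tfrac12\log\frac{1+Q^2}{1+P^2}\le\log k+1 .
\]
There are two cases.
\begin{itemize}
\item If $E_i(\xi)\le k^{-1/2}$, then $P\le2P_0$ and $Q\le Ck^{1/2}$ on $[0,\xi]$. Thus $e_{i+1}\ge2e_i$, $E_{i+1}\ge2E_i$ and $\vs_{i+1}\le Ck^{-1/2}$.
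\item If $E_i(\xi)>k^{-1/2}$, then \eqref{QP} gives $Q/P\ge ck^{1/2}P_0^{-2}$. Thus $E_{i+1}\ge E_i+1$.
\end{itemize}
At fixed $\xi$, the sum of $1/P$ over the levels in the second case is consequently at most $2/P_0$. It follows that $\vs_{i+1}\le1/100+Ck^{-1/2}+C/P_0\le1/10$, which closes the induction. It also follows that $e_i\le2e_j$ for all $i$.

From now on $C$ may depend on $P_0$ and $k$. Put $\nu=e_j$. All strain rates and stresses before $\mathsf U$ are bounded by $C\nu$, and
\[
\nu\le2k^j,\qquad E_j(\varepsilon)\le Cj,\qquad i-C\log(1/\xi)\le E_i(\xi)\le2k^i\xi .
\]
Let $\xi_b=\ee^{-c_1j}$ and $\xi_a=\xi_b^2$, with $c_1$ small. Using $\nu\ge e_i/2$ for $i=\lfloor c_1j/\log k\rfloor$, we get
\begin{equation}\label{ends}
\int_0^{\xi_a}\nu\ge j/2,\qquad\int_{\xi_b}^{\varepsilon}\nu\ge cj .
\end{equation}
None of these estimates depends on $Z(0)$.

\noindent\textbf{Step 2: Buckling.}
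In $\mathsf U$ we have $(e,\tau)=(\nu,-\vs_j\nu)$. Let $Z=\cot\alpha$ there, $m_s=2K/(1+K)$ and $m_d=(1+K)/2-m_s$. By \eqref{lam} and \eqref{angle},
\[
Z'=\mathfrak f:=2eZ+2\,\frac{\tau-m_d\,e\cos2\alpha\sin2\alpha}{m_s+m_d\sin^22\alpha}.
\]
Since $|\tau|\le e/10$, we have $\pm\mathfrak f>0$ at $Z=\pm1/m_d$. The initial values for which $Z$ leaves $[-1/m_d,1/m_d]$ through the upper end, and those for which it leaves through the lower end, form two disjoint, nonempty, relatively open sets. So we can choose $Z(0)$ with $|Z|\le1/m_d$ on $[0,\varepsilon]$. This defines $q_*$. Along this orbit
\begin{equation}\label{rate}
a:=\partial_Z\mathfrak f\in[K\nu/2,2K\nu],\qquad\partial_\tau\mathfrak f\ge1/2 .
\end{equation}
The coefficients of \eqref{ode} are compositions of $2j+O(1)$ smooth maps on compact sets, and only the last two depend on $K$. This gives the first part of (ii) and allows the small extension of $q_*$.

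\noindent\textbf{Step 3: Upper bounds.}
Number the nodes before $\mathsf U$ by $i=0,\dots,J$, and let $d_i=(\delta e,\delta\tau)$ in node $i$. Linearizing \eqref{lam} and \eqref{angle} gives, with $C$ independent of $\eta$,
\begin{gather*}
|\delta\mathsf M_i|\le C|\delta\alpha_i|+C\eta|\delta\mathsf M_{i+1}|\quad(i<J),\qquad|\delta\mathsf M_J|\lesssim\zeta|\delta Z|,\\
|d_{i+1}|+|\delta\alpha_i'|\le C|d_i|+C\nu(|\delta\alpha_i|+|\delta\mathsf M_i|).
\end{gather*}
Take $\Lambda_0=2C+2$ and $\eta\le1/(2C\Lambda_0)$, and set $N=\max_i\Lambda_0^{-i}|\delta\alpha_i|$. Summing the geometric series, we find
\[
N'\le C(|d_0|+\nu N)+O(\zeta\nu|\delta Z|),\qquad|\delta Z'-a\,\delta Z|\le\ee^{Cj}(|d_0|+\nu N+\zeta\nu|\delta Z|).
\]
For suitable $C'$ and large $C_1$, the quantity $|\delta Z|+\ee^{C'j}N$ therefore grows at most at the rate $a+C\nu$, with a source $\ee^{Cj}|d_0|$. Since $\int\nu\le Cj$, we obtain $|\Pi(\xi,\xi')|\le\ee^{Cj}\Gamma(\xi',\xi)$. The rest of (ii) follows by differentiation.

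\noindent\textbf{Step 4: Lower bound.}
Let $\bar\Gamma=\Gamma(0,\varepsilon)$. We first find an input which reaches $Z$. Consider the linearized system with the term $\delta\mathsf M_J$ omitted, and prescribe $d_J=(0,\nu)$. The relations \eqref{lam} express the four components of a node through those of the next node and its own angle. We can therefore solve from $\mathsf S_j$ outwards. Gronwall's inequality with weights geometric in $i$, as in Step 3, shows that the resulting input $d_0$ has Lipschitz norm at most $\ee^{Cj}$. By \eqref{rate},
\[
\delta Z(\varepsilon)\ge\frac12\int_0^\varepsilon\Gamma(\xi,\varepsilon)\nu\,d\xi\ge\frac{\bar\Gamma}{8K}.
\]
Now apply the same input to the full linearized system. By Step 3, the omitted term changes $\delta Z(\varepsilon)$ by at most $\zeta\ee^{Cj}\bar\Gamma$, with $C$ independent of $C_1$. So $\delta Z(\varepsilon)\gtrsim\bar\Gamma$ if $C_1$ is large.

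Next we show that $Z$ is visible in $Y$. The input and $\delta Y$ give all four components in $\mathsf N$. The four components of a node determine its angle by \eqref{angle}. They then determine the components of the next node by \eqref{lam}, at the price of a division by $v$. Solving inwards down to $\mathsf U$, again with geometric weights, we get
\[
\sup|\delta Z|\le\ee^{Cj}(1+\sup|\delta Y|).
\]
For large $K$ it follows that $\sup|\delta Y|\ge\ee^{-Cj}\bar\Gamma$. As $\delta Y$ has Lipschitz norm at most $\ee^{Cj}\bar\Gamma$, also $\sup_\xi|\int_0^\xi\delta Y|\ge\ee^{-Cj}\bar\Gamma$. Integrating by parts in \eqref{resp}, we conclude that
\[
\max_{0\le\xi'\le\xi\le\varepsilon}|H(\xi',\xi)|\ge\ee^{-Cj}\bar\Gamma .
\]
Let $(\xi_0,\xi_1)$ be a point where this maximum is attained. Then (iii) holds. Comparison with (ii) gives $\Gamma(0,\xi_0)\Gamma(\xi_1,\varepsilon)\le\ee^{Cj}$. By \eqref{ends} and \eqref{rate}, for large $K$ this forces $\xi_0<\xi_a$ and $\xi_1>\xi_b$, and (i) follows.
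\end{proof}

\subsection{Step II. Transmission between scales}

We choose $b$ large, then $K$ large, then $j_0$ large, and set
\[
j_n=j_0+n,\quad L_n=\ee^{bj_n},\quad h_n=\ee^{-3C_0j_n},\quad A_n=\ee^{-j_n^{3/2}},\quad\rho_0=1,\quad\rho_{n+1}=\rho_n/L_n .
\]
Thus every factor $\ee^{Cj_n}$ below is smaller than $L_n^{1/100}$, and $A_n^{1/4}$ is smaller than every factor $\ee^{-CKj_n}$. Working \emph{in units $n$} means applying the Navier--Stokes scaling which makes $\rho_n=1$, and dropping the index $n$. We put $w(t)=(1+t)^{-3/2}$.

\medskip\noindent\textbf{The vortices.}
Let $\Omega^\circ(0,r)$ be smooth, nonincreasing, constant near $0$ and zero for $r\ge2$, with $\partial_r\Omega^\circ(0,1)<0$. Let $U^\circ=\Omega^\circ(t,r)x^\perp$ solve the heat equation. Its shear rate is $\gamma^\circ=-r\partial_r\Omega^\circ/2$. Since $r^{-2}\gamma^\circ$ solves the radial heat equation in $\R^6$, we have $0<\gamma^\circ(t,1)\lesssim(1+t)^{-3}$. We normalize so that $\int_0^\infty\gamma^\circ(t,1)\,dt=1$.

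For $n\ge1$ take the laminate of Proposition \ref{P1} with $j=j_n$, and define in units $n$
\[
U_n=(\xi_1-\xi_0)U^\circ,\qquad\tau^\circ(t)=(\xi_1-\xi_0)\gamma^\circ(t,1),\qquad\xi^\circ(t)=\xi_0+\int_0^t\tau^\circ,\qquad\Gamma(t)=\Gamma(\xi_0,\xi^\circ(t)).
\]
Then $0\le\xi_1-\xi^\circ(t)\lesssim t^{-2}$.

\medskip\noindent\textbf{The rings.}
Ring $n$ consists of this laminate, with initial state $q_*(\xi_0)$ and, in units $n$, with
\begin{equation}\label{theta}
\theta(r)=\bar\theta\,\chi_0\Bigl(\frac{r-1}{h}\Bigr),\qquad c_*\,\frac{\bar\theta\,h\,H_*}{\tau^\circ(0)}=L^4\frac{A_n}{A_{n+1}} .
\end{equation}
Here $\chi_0(s)=\exp(-1/(1-s^2))\mathbf 1_{|s|<1}$, and $c_*$ is an absolute constant fixed in Step III. By Proposition \ref{P1} and the choice of $K$,
\begin{equation}\label{sizes}
\Gamma(\xi_0,\xi_a)\ge L^{200},\qquad\bar\theta\le\ee^{Cj}L^4/\Gamma_*\le L^{-100}.
\end{equation}

\medskip\noindent\textbf{Weights.}
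We write $f\pr_kW$ if, for all $t$ and $R$, the $C^{k,1/2}$ norm of $f(t,R\,\cdot)$ on $\{1/2\le r\le2\}$ is at most $W(t,R)$. With $\delta=1/100$, let
\[
W^\beta(t,R)=\frac{R^{2-\delta}}{(1+R)^{\beta+2-\delta}}\Bigl(1+\frac t{(1+R)^2}\Bigr)^{-3/2},\qquad W_n^\beta=\rho_n^{-2}W^\beta\Bigl(\frac t{\rho_n^2},\frac R{\rho_n}\Bigr),\qquad W_n=W_n^{6-\delta}.
\]
In units $n$ and for $R\sim1$,
\begin{equation}\label{cross}
W_m^\beta\lesssim\rho_m^{\beta-2}w\quad(m\ge n),\qquad W^\beta_m\lesssim\rho_m^{-1+\delta}w\quad(m<n).
\end{equation}

\begin{lemma}[Weighted estimate]\label{LW}
Let $\bar u$ be a circular flow with $\bar u\pr_6\varepsilon_*/R$, where $\varepsilon_*$ is small. For a symmetric stress $\sigma$, let $v=\cL\sigma$ solve $v=\cS(\sigma-\bar u\otimes v-v\otimes\bar u)$. Let $k\le6$.

If $\sigma\pr_kW^\beta$ with $\beta\in\{3,6-\delta\}$, then $Dv\pr_kCW^\beta$. The same holds with $\beta=9$ if the modes $0,\pm4$ of $\sigma$ vanish. If $\sigma$ is supported in $\{r\le2\}$, the conclusion holds for $R\ge10$ with $k=3$, even if the hypothesis holds only with $k=0$.
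\end{lemma}

The proof is in Appendix \ref{appA}. By scaling and linearity, the lemma extends to sums of the weights $W_n^\beta$. By causality, the weights may be multiplied by nondecreasing functions of $t$.

Fix $M\ge1$, keep only the rings $1,\dots,M$, and let $u_0^M=\sum_{n\le M}U_n(0)$.

\begin{lemma}[Circular solution]\label{LB}
The effective system has a circular solution $\bar u=\Omega(t,r)x^\perp$ on $[0,1]$, with data $u_0^M$, such that
\[
D\Bigl(\bar u-\sum_{n\le M}U_n\Bigr)\pr_6\sum_{n\le M}L_n^{-90}W_n^3 .
\]
On ring $n$, in units $n$, its state is $q_*(\bar\xi)$, where $\bar\xi=\xi_0+\int_0^t\bar\tau$ and $|\bar\tau-\tau^\circ|\lesssim(h+L^{-1/2})w$.
\end{lemma}

\begin{proof}
For a circular flow the convective term is a gradient and $e=0$. The stress of a ring is $\bar\sigma=2\theta Y_\tau(q_*(\bar\xi))\bar\tau$, where $\bar\tau(1-\theta Y_{\tau,2}(q_*(\bar\xi)))$ is the shear rate. We have $DU_n\pr_6Cj_n^{-4}W_n^3$. By \eqref{cross}, every field obeying the stated bound satisfies the estimate for $\bar\tau$, so $\bar\xi$ stays in the domain of $q_*$. For such fields, $\bar\sigma$ and its Lipschitz constant with respect to $D\bar u$ carry the factor $\bar\theta\ee^{Cj}\le L^{-99}$. Lemma \ref{LW}, with zero drift, shows that $\bar u\mapsto\sum U_n+\cS(\sum\bar\sigma_n)$ is a contraction.
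\end{proof}

From now on $\cL$ refers to this flow, for which $\varepsilon_*\lesssim j_0^{-3}$.

\begin{lemma}[Transmission]\label{LT}
Let $0\le n\le M$, $L=L_n$ and $j=j_n$. In units $n+1$, let $\sigma$ be a symmetric stress supported in $\{1/2\le r\le2\}$, with $\sigma\pr_0O(L^{1/20})w$. Let $\mathbf s(t,r)\in\mathbb C^2$ be its coefficient of $\ee^{4i\varphi}$, and assume that
\begin{equation}\label{cum}
\int\sup_{t\le L^{1/2}}\Bigl|\int_0^t\mathbf s(t',r)\,dt'\Bigr|\,dr\le C .
\end{equation}
Set $\fM=\int_0^{L^{1/2}}\!\int\sigma:\nabla\nabla^\perp\bar z^4\,dx\,dt$. Then in units $n$, for $L^{-1}\le t\le1$, the coefficient $\psi_4$ of $\ee^{4i\varphi}$ in the stream function of $\cL\sigma$ satisfies
\[
\psi_4=L^{-4}\bigl(\fM'\Psi+O(L^{-1/5})\bigr)\quad\text{in }C^1([1/2,2]),\qquad\fM'=\fM+O(j^{-2}).
\]
The function $\Psi$ does not depend on $\sigma$. Both $\Psi$ and $\partial_r\Psi$ are Lipschitz on $[0,1]\times[1/2,2]$, uniformly in $n$, and $\Psi(0,r)=c_2r^{-4}$ with an absolute constant $c_2\ne0$.
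\end{lemma}

\begin{proof}
We work in units $n+1$. Write the mode $4$ of the vorticity as $r^4g(t,r)\ee^{4i\varphi}$, and regard $g$ as a radial function on $\R^{10}$. Then $\psi_4=r^4\Delta^{-1}g$ and
\[
\partial_tg=\Delta g+\mathcal Vg+S,\qquad\mathcal Vg=-4i\Omega g+4ir^{-1}\partial_r\bar\omega\,\Delta^{-1}g .
\]
Here $\bar\omega$ is the vorticity of $\bar u$, and $S$ comes from $\operatorname{curl}\dv\sigma$. For radial functions, $|\Delta^{-1}g|+r|\partial_r\Delta^{-1}g|\lesssim r^{-8}\|g\|_{L^1}$. Hence the norm of $\mathcal V$ on $L^1(\R^{10})$ is $\lesssim\mathfrak v(t):=\|\Omega\|_{L^\infty}+\int|\partial_r\bar\omega|\,dr$. By Lemma \ref{LB},
\begin{equation}\label{pot}
\mathfrak v\lesssim\sum_m\rho_m^{-2}\Bigl(j_m^{-4}(1+t/\rho_m^2)^{-2}+L_m^{-90}(1+t/\rho_m^2)^{-5/4}\Bigr).
\end{equation}
In particular $\int\mathfrak v\lesssim1$.

Put $t_0=L^{1/2}$. The heat response to $S$ is estimated near the support of $S$ by the Schauder estimate, and elsewhere by the Gaussian kernel. With Duhamel's formula for $\mathcal V$, this gives
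\[
\|g\|_{L^1}\lesssim L^{1/20},\qquad\int|x||g(t_0)|\,dx\lesssim L^{1/20}t_0^{1/2}.
\]
For the first moment we also used $\int_0^{t_0}\!\int r|\partial_r\bar\omega|\,dr\,dt\lesssim1$. In the same way, the part of $S$ after time $t_0$ contributes $O(L^{1/20}t_0^{-1/2})=O(L^{-1/5})$ to $g$ in $L^1$. We discard it.

\noindent\textbf{Step 1: The mass of $g$.}
Let $f$ solve the adjoint equation on $[0,t_0]$ with $f(t_0)=1$. By \eqref{pot},
\[
\|f(t)-1\|_{L^\infty}\lesssim\int_t^{t_0}\mathfrak v\lesssim j^{-3}(1+t)^{-1}+L^{-3/2}.
\]
By interior parabolic regularity, the same bound holds on $\{1/2\le r\le2\}$ for $f-1$ in $C^4$ and for $\partial_tf$ in $C^2$. So the size and the total variation in time of $f-1$, measured there in $C^2$, are $\lesssim j^{-3}\log L\lesssim j^{-2}$. Up to an absolute factor,
\[
\int g(t_0)=\fM':=\int_0^{t_0}\!\!\int\sigma:\nabla\nabla^\perp(\bar z^4f)\,dx\,dt .
\]
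An integration by parts in time and \eqref{cum} give $\fM'=\fM+O(j^{-2})$.

\noindent\textbf{Step 2: Comparison with a point source.}
We have $\int_{t_0}^L\mathfrak v\lesssim L^{-1/2}$. In view of the first moment bound, $g(L)$ is within $O(L^{1/20}(t_0/L)^{1/2})=O(L^{-1/5})$ in $L^1$ of its mass $\int g(t_0)$ times the heat kernel. Let $g^\circ$ solve the homogeneous equation with $\bar u$ replaced by $U_n$ (by $0$ if $n=0$), starting from the Dirac mass. Then $g^\circ(L)$ is within $O(L^{-1})$ of the heat kernel. On $[L,L^2]$, the contribution of $\bar u-U_n$ to $\mathfrak v$ has integral $O(L^{-1})$. Therefore
\[
\Bigl\|g(t)-g^\circ(t)\int g(t_0)\Bigr\|_{L^1}\lesssim L^{-1/5}\qquad(L\le t\le L^2).
\]
We pass to units $n$ and let $\Psi$ be the appropriate multiple of $r^4\Delta^{-1}g^\circ$. In these units, the coefficients of the equation for $g^\circ$ are uniformly smooth and the initial datum vanishes away from the origin. Local parabolic regularity gives the stated properties of $\Psi$.
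\end{proof}

\subsection{Step III. The cascade}

We start the cascade with a \emph{seed} $\sigma_{M+1}$. In units $M+1$, it equals $sA_{M+1}$ times a fixed smooth stress with modes $\pm4$, supported in $\{0<t<1,\ 1/2<r<2\}$ and having $\fM=1$. Here $s\in[1/2,2]$ is a parameter.

The result of the cascade is measured by the average $\Lambda(u)$ of $\ee^{-4i\varphi}u\cdot x/|x|$ over $\{L_0^{-1}\le t\le2L_0^{-1},\ 1\le r\le2\}$. We normalize it so that it equals $1$ for the stream function $2\operatorname{Re}(c_2A_1L_0^{-4}r^{-4}\ee^{4i\varphi})$. Finally, in units $n$, let
\[
\varkappa(t)=L^{-20}+\Gamma(t)/\Gamma_* .
\]

\begin{proposition}[Cascade]\label{PC}
Let $\tilde u$ be a symmetric divergence-free field on $[0,T]$, $T\le1$, which is smooth in $x$ and has finite energy. Let $\tilde\sigma_n$ be the stress of ring $n$ in the flow of $\tilde u$, and put $\sigma_n=\tilde\sigma_n-\bar\sigma_n$. Assume that
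\begin{equation}\label{approx}
\tilde u=\ee^{t\Delta}u_0^M+\cS\Bigl(\sum_{n\le M}\tilde\sigma_n+\sigma_{M+1}-\tilde u\otimes\tilde u\Bigr)+u^{\rm res},\qquad Du^{\rm res}\pr_0\sum_{n\le M}A_n^2W_n .
\end{equation}
Assume also that for each $n\le M$, in units $n$, the stress $\sigma_n$ is supported in $\{2/3\le r\le3/2\}$ and
\begin{equation}\label{boot}
\sigma_n\pr_0L^{1/20}A\,\varkappa(t)\,w(t).
\end{equation}
Then \eqref{boot} holds with $L^{1/40}$ in place of $L^{1/20}$. In units $n$, the points of ring $n$ change their radius by at most $A^{1/2}$, and $\|\nabla\tilde u\|_{C^{1/2}(1/2\le r\le2)}\lesssim1$. If $T=1$, then $|\Lambda(\tilde u)|=s+O(1/j_0)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The velocity.}
Let $v=\tilde u-\bar u$. Then
\[
v-u^{\rm res}=\cL\Bigl(\sum_{m\le M+1}\sigma_m-v\otimes v-\bar u\otimes u^{\rm res}-u^{\rm res}\otimes\bar u\Bigr).
\]
Non-circular symmetric fields are controlled by their strain on each annulus, by Korn's inequality. Circular fields are recovered by integrating the shear from infinity. Hence a bound $Dv\pr_0C\sum L_m^{1/20}A_mW_m$ implies
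\[
v\otimes v\pr_0C\sum j_m^2L_m^{1/10}A_m^2W_m .
\]
The products of two circular fields have gradient divergence and can be omitted from the terms with $\bar u$. Lemma \ref{LW}, a contraction argument and uniqueness for \eqref{eff} with given $\sigma$ now yield
\[
v=\sum_m\cL\sigma_m+v^{\rm err},\qquad Dv^{\rm err}\pr_0C\sum_mA_m^{3/2}W_m .
\]

Fix $n$, work in units $n$, and take all norms on $\{1/2\le r\le2\}$. Let $v'$ be the part of $\cL\sigma_{n+1}$ with modes $0,\pm4$, and let $v''=v-v'$. We claim that
\begin{equation}\label{vv}
\|Dv'\|_{C^3}\lesssim L^{-4+1/10}Aw,\qquad\|Dv''\|_{C^{1/2}}\lesssim L^{1/10}Aw\,\bigl(L^{-7}+\varkappa(t)+\mathbf 1_{t\ge L}\bigr).
\end{equation}
This follows from Lemma \ref{LW} and \eqref{cross}. The higher modes of $\sigma_{n+1}$ (with $\beta=9$), the rings $m\ge n+2$ and $v^{\rm err}$ give the term $L^{-7}$. Ring $n$ gives $\varkappa$. For $m<n$ we have $A_m/A\le\rho_m^{1/10}$, so these rings contribute $O(Aw)$ at all times. For $t\le L$ they have not yet been amplified, that is $\varkappa_m\le2L_m^{-20}$, and they contribute $O(L^{-20}Aw)$.

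\noindent\textbf{Step 2: Linearization on the ring.}
The circular solution is invariant under rotations, so we may subtract from $v$ a rigid rotation with time-dependent angular velocity. The angle of this rotation is $O(L^{1/10}A)$ for $t\le L$. After the subtraction, \eqref{vv} controls $\nabla v$. The flow of $\tilde u$ then differs from that of $\bar u$ by $O(L^{1/10}A)$ in $C^{1,1/2}$. This proves the assertions on the radius and on $\nabla\tilde u$.

The inputs $e$ and $\tau-\bar\tau$ of \eqref{ode} are $O(L^{1/5}Aw)$ in $C^{1/2}$. By Proposition \ref{P1}, all constants in the second-order expansion of \eqref{ode} are at most $\ee^{CKj}$. Hence the linear formula \eqref{resp} holds for the rates, with a remainder $O(A^{3/2}w)$. The last term of \eqref{resp}, and the changes of position and of frame of $\bar\sigma_n$, are multiplied by $\theta$ and contain no factor $\Gamma$. By \eqref{sizes} we obtain, along trajectories and in $C^{1/2}$,
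\begin{equation}\label{sig}
\sigma_n=2\theta\,\partial_t\mathcal H+O(L^{-90}Aw),\qquad\mathcal H(t,y)=\int_0^tG(\bar\xi(t'),\bar\xi(t))\,e(t',y)\,dt'.
\end{equation}
Since $|\bar\xi-\xi^\circ|\lesssim h$, the kernel and its derivatives are bounded by $\ee^{Cj}\Gamma(t)/\Gamma(t')$.

Write $e=e'+e''$, where $e'$ is the linear contribution of $v'$. The field $v'$ is smooth, and $e=0$ for $\bar u$. Therefore $e'$ and $e''$ obey in $C^{1/2}$ the first and the second bound in \eqref{vv}, respectively.

To compute $e'$, note that the linearized displacement is $\nabla^\perp\phi$, where $\partial_t\phi+\Omega\partial_\varphi\phi$ is the stream function of $v'$. The integral $\int_0^te'$ is the tangential strain $\partial_\varphi\partial_r(\phi/r)$ of this displacement. So the mode $0$ does not contribute. With $\Theta=\int_0^t\Omega$ and with $\varphi$ the initial polar angle,
\begin{equation}\label{eprime}
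e'=2\operatorname{Re}\Bigl[\Bigl(4i\,\ee^{4i\Theta}\partial_r\frac{\psi_4}r+\frac{16\,\partial_r\Omega}{r}\int_0^t\psi_4\ee^{4i\Theta}\,dt'\Bigr)\ee^{4i\varphi}\Bigr].
\end{equation}

\noindent\textbf{Step 3: Amplification.}
We argue by downward induction on $n$. The hypothesis is that $\sigma_{n+1}/A_{n+1}$ satisfies \eqref{cum}, with a moment $\fM_{n+1}$ such that $1/4\le|\fM_{n+1}|\le4$. It is true for the seed. It is needed only for $t\ge L^{-1}$, and the time interval in \eqref{cum} has elapsed by then.

Define $t_a$ by $\xi^\circ(t_a)=\xi_a$, so that $\ee^{-Cj}\le t_a\lesssim\ee^{-cj}$. By Lemma \ref{LT} and \eqref{eprime}, on the ring and for $L^{-1}\le t\le t_a$,
\begin{equation}\label{input}
e'=L^{-4}A_{n+1}\Bigl(\operatorname{Re}\bigl[\fM_{n+1}'\mathsf E(t)\ee^{4i\varphi}\bigr]+O(h)\Bigr).
\end{equation}
Here $\mathsf E$ is Lipschitz and $\mathsf E(0)=-40ic_2$. Interpolating the error in Lemma \ref{LT} with the first bound in \eqref{vv} also gives $\|e'\|_{C^{1/2}}\lesssim L^{-4}A$ on this interval.

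We now bound the contributions to $\int_0^t\frac{\Gamma(t)}{\Gamma(t')}\|e(t')\|_{C^{1/2}}\,dt'$.
\begin{itemize}
\item The term $e'$ on $[L^{-1},t_a]$ gives $O(L^{-4}A\Gamma(t))$.
\item The term $e'$ on $[0,L^{-1}]$ gives $O(L^{-5+1/10}A\Gamma(t))$. On $[t_a,t]$ it gives less, because $\Gamma(t_a)\ge L^{200}$.
\item The term $e''$ gives $O(L^{-6}A\Gamma(t)+L^{1/10}A)$. Here we use that $\varkappa(t')\Gamma(t)/\Gamma(t')\le L^{-20}\Gamma(t)+1$, and that $\Gamma(t)/\Gamma(t')\le2$ for $t'\ge L$.
\end{itemize}
Together with \eqref{sig} and \eqref{sizes}, this yields
\[
\|\sigma_n\|_{C^{1/2}}\le\ee^{Cj}A\bigl(\Gamma(t)/\Gamma_*+L^{-89}\bigr)w .
\]
This is the improvement of \eqref{boot}.

\noindent\textbf{Step 4: The emitted moment.}
Set $\mathsf B=L^{-4}A_{n+1}\fM'_{n+1}\mathsf E(0)/\tau^\circ(0)$. We claim that
\begin{equation}\label{out}
\mathcal H(t,y)=\operatorname{Re}(\mathsf B\ee^{4i\varphi})\,H(\xi_0,\xi^\circ(t))+O(\ee^{-cj}|\mathsf B|H_*).
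\end{equation}
Since $H_*\ge\ee^{-C_0j}\Gamma_*$, the last two contributions listed above belong to the error. So do the term $O(h)$ in \eqref{input} and the replacement of $\bar\xi$ by $\xi^\circ$, whose relative size is $O(\ee^{2C_0j}h)$.

In the remaining integral we change variables to $\xi'=\xi^\circ(t')\in[\xi_0,\xi_a]$. The kernel $G=-\partial_{\xi'}H$ is then integrated against $\mathsf E/\tau^\circ$, whose relative total variation is $O(t_a)$. We integrate by parts. The term at $\xi_a$ is negligible by \eqref{sizes}, and the integral term is controlled by $|H|\le H_*$ from Proposition \ref{P1}(iii). This proves \eqref{out}.

For $t\le L_{n-1}^{1/2}$ we may evaluate \eqref{sig} along the trajectories of $\bar u$, with an error $O(A^{5/4}w)$. Up to negligible terms, the Eulerian coefficient $\mathbf s$ is thus $2\theta\ee^{-4i\Theta}$ times the coefficient of $\ee^{4i\varphi}$ in $\partial_t\mathcal H$. The total variation of $\Theta$ on this time interval is $O(j^{-4})$. Hence
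\[
\int_0^t\mathbf s\,dt'=\theta\,\mathsf B\bigl(H(\xi_0,\xi^\circ(t))+O(j^{-4}H_*)\bigr)+O(L^{-80}A).
\]
At $t=L_{n-1}^{1/2}$ we have $\xi_1-\xi^\circ\lesssim L^{-1}$, so $H(\xi_0,\xi^\circ(t))$ may be replaced by $H(\xi_0,\xi_1)$. The pairing with $\nabla\nabla^\perp\bar z^4$ is an absolute multiple of $\int(\mathbf s_1\pm i\mathbf s_2)r^3\,dr$, with a fixed sign. As $H$ is a real vector, $|H_1\pm iH_2|=|H|$. Therefore, with an absolute constant $c_*>0$,
\[
A_n|\fM_n|=c_*\frac{\bar\theta hH_*}{\tau^\circ(0)}L^{-4}A_{n+1}|\fM'_{n+1}|\,\bigl(1+O(j^{-4})\bigr).
\]
This is the constant used in \eqref{theta}. We conclude that $|\fM_n|=|\fM_{n+1}|+O(j_n^{-2})$, and that $\sigma_n/A_n$ satisfies \eqref{cum} with an absolute constant. Since $\sum j_n^{-2}\lesssim1/j_0$, the induction closes and $|\fM_1|=s+O(1/j_0)$.

Finally we apply Lemma \ref{LT} with $n=0$. The rings $m\ge2$ and $v^{\rm err}$ contribute $O(L_0^{-6}A_1)$ to the velocity on $\{1\le r\le2\}$, and $\Lambda(\bar u)=0$. This gives $|\Lambda(\tilde u)|=s+O(1/j_0)$.
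\end{proof}

\subsection{Proof of Theorem \ref{main}}

The following statement, proved in Appendix \ref{appB}, replaces a ring by a genuine viscosity coefficient.

\begin{proposition}[Realization of a ring]\label{PR}
Fix one of the rings, in its own units, a smooth compactly supported divergence-free initial velocity, and $T_0<\infty$. There is an integer $N$ such that for all $B,\epsilon>0$ there exists a smooth symmetric function $\mu_0:\R^2\to[K^{-1},K]$, equal to $1$ where $\theta=0$, with the following property.

Let $T\le T_0$, and let $f$ be a force which is smooth in $x$ and supported in $\{r\le10\}$, with $\|f\|_{L^2(0,T;H^N)}\le B$. Suppose that the effective system with force $f$ has a solution $\tilde u$ on $[0,T]$ with $\|\nabla\tilde u\|_{L^\infty C^{1/2}}\le B$. Then \eqref{NS} with force $f$ and initial viscosity $\mu_0$ has a solution $u$ on $[0,T]$. It is smooth in $x$, $\|\nabla u\|_{L^2L^\infty}$ is bounded independently of $f$ and $T$, and on $[0,T]\times\{r\le10\}$ the velocities and the flows satisfy
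\[
\|u-\tilde u\|_{L^2}+\|X-\tilde X\|_{L^\infty}\le\epsilon .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu_{0,n}$ be given by Proposition \ref{PR} for ring $n$. We take $T_0=\rho_n^{-2}$; the initial velocity and the numbers $B_n,\epsilon_n$ are specified below and do not depend on $M$. Define
\[
\mu_0=1+\sum_{n\ge1}(\mu_{0,n}-1),\qquad u_0=\sum_{n\ge1}U_n(0).
\]
These data are smooth outside the origin and trivial for $r\ge2\rho_1$. Moreover $\|u_0\|_{L^2}+\|u_0\|_{\dot H^{-1}}\lesssim\sum j_n^{-4}$. So they satisfy the conditions of the theorem if $j_0$ is large.

Let $(\mu,u)$ be the smooth local solution of \eqref{NS} with force $\dv\sigma_{M+1}$, whose data are these sums truncated at $n=M$. It is symmetric, and its energy is bounded uniformly in $M$ and $s$.

\noindent\textbf{Step 1: Localization.}
Suppose that on $[0,T]$ the non-constant part of $\mu$ coming from each ring stays in $\{2/3\le r\le3/2\}$, in the units of that ring. Work in units $n$. Let $\psi$ be the stream function of $u$, normalized to have zero mean on $\{1/2\le r\le2\}$. Let $\chi$ be a radial cutoff equal to $1$ on $[1/4,4]$ and supported in $[1/5,5]$. Then $u^{(n)}=\nabla^\perp(\chi\psi)$ solves \eqref{NS} with the single viscosity $\mu_{0,n}$ and with a force $f_n$ supported where $\chi$ varies. Its initial value does not depend on $M$.

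Near the support of $f_n$ the viscosity is constant. The energy bound gives $\pi\in L^2L^2$ and $\partial_tu\in L^2H^{-1}$. By the usual interior estimates for the two-dimensional vorticity equation, on compact parts of the constant-viscosity region, $\psi$ is bounded in $L^\infty_tC^l$ and $\partial_t\psi,\pi$ are bounded in $L^2_tC^l$, for every $l$. These bounds depend on $n$ and $l$, but not on $M$, $s$ or the choice of the $\mu_{0,m}$. In particular they bound $f_n$ in $L^2H^N$.

Let $\tilde u^{(n)}=\nabla^\perp\tilde\psi^{(n)}$ solve the effective system for ring $n$, with the same initial velocity and force as $u^{(n)}$ and with the same normalization of the stream function. It is symmetric, and it satisfies the same interior estimates away from the ring. We choose $B_n$ larger than twice these bounds, the bound for $f_n$, and the bound for $\nabla\tilde u$ in Proposition \ref{PC}.

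\noindent\textbf{Step 2: Gluing.}
Let $\chi'$ be a radial cutoff equal to $1$ on $[1/2,2]$ and supported in $[1/3,3]$. With each term written in its own units, set
\[
\tilde u=u+\sum_{n\le M}\nabla^\perp\bigl(\chi'(\tilde\psi^{(n)}-\psi)\bigr).
\]
Near ring $n$ this field equals $\tilde u^{(n)}$. It solves the vorticity equation of the effective system with the seed, up to errors $\partial_tg_n+g_n'$. The functions $g_n,g_n'$ are supported where $\chi'$ varies, and they are bounded by spatial derivatives of $\tilde\psi^{(n)}-\psi$ there.

As long as $\|\nabla\tilde u^{(n)}\|_{C^{1/2}}\le B_n$, Proposition \ref{PR} makes this difference small in $L^2$. By interpolation with the interior estimates, $g_n$ and $g'_n$ then tend to zero in $L^\infty_tC^l$ as $\epsilon_n\to0$. The error is symmetric and has zero integral. The strain of the Stokes flow which it generates therefore vanishes to second order at the origin and is $O(r^{-6})$ at infinity, on the bounded time interval considered. We choose $\epsilon_n\le1/100$ so small that this strain is $\pr_0A_n^2W_n$. Then \eqref{approx} holds.

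We now use a continuity argument. Consider the largest interval in $[0,1]$ on which the following hold for all $n\le M$: the solutions $u$ and $\tilde u^{(n)}$ are smooth in $x$, the real and the effective rings stay in $\{2/3\le r\le3/2\}$, $\|\nabla\tilde u^{(n)}\|_{C^{1/2}}\le B_n$, and \eqref{boot} is satisfied. All this is true for a short time, as $\sigma_n(0)=0$.

Proposition \ref{PC} improves \eqref{boot}, the position of the effective rings and the bound for $\nabla\tilde u^{(n)}$. Proposition \ref{PR} improves the position of the real rings and bounds $\nabla u$ in $L^2L^\infty$ near them; elsewhere the interior estimates apply. So the solutions can be continued (see Appendix \ref{appB}), and the interval is $[0,1]$. Since $\tilde u=u$ for $r\ge1$,
\begin{equation}\label{final}
|\Lambda(u)|=s+O(1/j_0),\qquad\text{uniformly in }M .
\end{equation}

\noindent\textbf{Step 3: Convergence.}
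For fixed $M$, the smooth solution depends continuously on $s$. Let $\ell\in[1,3/2]$. By \eqref{final}, there is $s_M\in[1/2,2]$ for which the corresponding solution $(\mu^M,u^M)$ satisfies $|\Lambda(u^M)|=\ell$.

As $M\to\infty$, the initial viscosities converge to $\mu_0$ in $L^1_{\rm loc}$, the initial velocities converge to $u_0$ in $L^2$, and $\|\sigma_{M+1}\|_{L^2L^2}\lesssim A_{M+1}\to0$. By the energy bound and the Aubin--Lions lemma, a subsequence of $u^M$ converges weakly in $L^2H^1$ and strongly in $L^2_{\rm loc}$. By the stability theorem for transport equations \cite{DL}, $\mu^M$ converges strongly in $L^2_{\rm loc}$.

The limit is a finite-energy solution of the unforced system \eqref{NS} on $[0,1]$, with data $(\mu_0,u_0)$ and with $|\Lambda(u)|=\ell$. We continue it for $t\ge1$ by the existence theorem. Different values of $\ell$ give different solutions.
\end{proof}

\appendix

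\section{Proof of Lemma \ref{LW}: The weighted estimate}\label{appA}

First let $\bar u=0$. The kernel $\mathcal K(t,x)$ of $\sigma\mapsto D\cS\sigma$ acts only on the trace-free part of $\sigma$, and $|\nabla^l\mathcal K|\lesssim(|x|+\sqrt t)^{-4-l}$. Identify trace-free symmetric matrices with complex numbers. A symmetric field then changes sign under the rotation by $\pi/2$. Thus each radial shell of $\sigma$ is orthogonal to the polynomials of degree less than $d=2$, and $D\cS\sigma$ vanishes to order $d$ at the origin. If the modes $0,\pm4$ are absent, the same holds with $d=6$.

Subtracting Taylor polynomials in $y$ and in $x$, we may replace $\mathcal K(t,x-y)$ by a kernel bounded by
\[
C(|x||y|)^d(|x|+|y|+\sqrt t)^{-2d-4},
\]
with the corresponding bounds for derivatives. The only exception is the region $|x|\sim|y|$, $t\lesssim|x|^2$. There we use the Schauder estimate in $L^\infty_tC^{k,1/2}$. It follows from the bound $C4^l\ee^{-c4^lt}$ for the $L^1$ norm of the $l$-th Littlewood--Paley block of $\mathcal K(t)$.

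Integrating in time, we find that a dyadic shell $|y|\sim R'$ contributes at $|x|\sim R$ at most
\begin{align*}
&C(R/R')^d\,W^\beta(t,R')&&\text{if }R'\ge R,\\
&C\Bigl(\frac{R'}R\Bigr)^{d+2}\Bigl(\frac{1+R'}{1+R}\Bigr)^2W^\beta(0,R')\Bigl(1+\frac t{(1+R)^2}\Bigr)^{-3/2}&&\text{if }R'\le R .
\end{align*}
Since $\beta\ge3$, we have $W^\beta(t,R')\le C(R'/R)^{2-\delta}W^\beta(t,R)$ for $R'\ge R$. So the first sum is at most $CW^\beta(t,R)$. The same is true of the second sum, because $\beta<d+4$.

For general $\bar u$, the operator $\cL$ preserves angular modes. The circular part of $v$ makes $\dv(\bar u\otimes v+v\otimes\bar u)$ a gradient. The remaining part is orthogonal to rigid motions on each annulus. By Korn's inequality in H\"older spaces, it satisfies $v\pr_{k+1}CRW^\beta$ whenever $Dv\pr_kW^\beta$. Hence the drift term is $\pr_kC\varepsilon_*W^\beta$, and a Neumann series gives the estimate.

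Outside the support of $\sigma$, the only source near the diagonal is the drift term, which has one derivative more than $Dv$. Iterating this observation proves the last assertion. \qed

\section{Proof of Proposition \ref{PR}: Realization of a ring}\label{appB}

We use the following standard facts, for \eqref{NS} with smooth viscosity and for the effective systems. In each case the stress is a uniformly elliptic linear function of $Du$, whose coefficients solve ordinary differential equations along trajectories. The energy method gives local existence and uniqueness in $H^N$ for large $N$, and continuous dependence on the force and on the stress law. All Sobolev norms stay bounded as long as $\nabla u$ is bounded in $C^{1/2}$. For \eqref{NS}, a bound in $L^1L^\infty$ is enough.

\medskip\noindent\textbf{Step 1: Smooth profiles.}
Let the ring have $I$ levels of layers, the first being the concentric one. Let $m_0=1,m_1,\dots,m_I$ be the successive viscosities. The initial normal at level $i$ has constant components $(c_i,d_i)$ in the polar frame. Let $\chi_i(\vartheta_i)$ be a smooth $2\pi$-periodic approximation, with values in $[0,1]$, of the indicator function of the layers. Its transitions have relative width $\delta'$. We multiply $\chi_1$ by a cutoff which vanishes for $\theta\le\delta'$ and equals $1$ for $\theta\ge2\delta'$. Set
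\[
\mathfrak m(|y|,\vartheta)=m_0(1-\chi_1)+\chi_1\bigl(m_1(1-\chi_2)+\chi_2(\cdots)\bigr),\qquad\vartheta\in\mathbb T^I .
\]
The rules \eqref{lam} and \eqref{angle} extend to this profile. At level $i$, the pair $(e,\tau)$ is independent of $\vartheta_i$, and $(p,\gamma)$ is averaged over $\vartheta_i$.

The resulting stress is a function of $|y|$ and of the strain history. As $\delta'\to0$ it converges, with all derivatives and uniformly for histories bounded in $L^2_t$, to the stress of the ring. Indeed, the transition layers have measure $O(\delta')$, the laminate equations are smooth uniformly in the profile, and $|\partial_r^l\theta|\le C_{l,\epsilon'}\theta^{1-\epsilon'}$ for every $\epsilon'>0$. By continuous dependence, we can fix $\delta'$ so that the effective solution for $\mathfrak m$ exists on $[0,T]$, is bounded in $H^N$, and is within $\epsilon/2$ of $\tilde u$, for all admissible $f$ and $T$.

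Now consider the symmetric initial viscosities
\[
\mu_0^\vartheta(y)=\mathfrak m(|y|,\vartheta+\Phi(y)),\qquad\Phi_i=\lambda_i(c_i\log|y|+d_i\arg y),\qquad\lambda_id_i\in4\mathbb Z,
\]
where $\lambda_1\to\infty$ and $\lambda_{i+1}/\lambda_i\to\infty$. We show that $\mu_0^0$ has the required property far enough along such a sequence.

\medskip\noindent\textbf{Step 2: Estimates independent of $\lambda$.}
We replace $f$ by its Leray projection and regard the solutions as functions of $(t,y,\vartheta)$. With $v=\partial_tX$ and $F=\nabla_yX$,
\begin{equation}\label{lag}
\partial_tv=\dv_y\mathcal P+f\circ X,\qquad\mathcal P=\bigl(2\mu_0^\vartheta\operatorname{sym}(\nabla_yv\,F^{-1})-\pi\,\mathrm{Id}\bigr)\cof F,\qquad\cof F:\nabla_yv=0 .
\end{equation}
Let $\chi$ be a radial cutoff equal to $1$ near the ring. Let $\tilde\chi$ vanish near the ring and equal $1$ outside a compact subset of the interior of $\{\chi=1\}$. We use the vector fields
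\[
\partial_{\vartheta_i},\qquad\chi\,y\cdot\nabla_y-\sum_i\lambda_ic_i\partial_{\vartheta_i},\qquad\chi\,y^\perp\cdot\nabla_y-\sum_i\lambda_id_i\partial_{\vartheta_i},\qquad\tilde\chi\,\partial_{y_1},\qquad\tilde\chi\,\partial_{y_2}.
\]
Let $\|g\|_l$ be the sum of the $L^2(\R^2\times\mathbb T^I)$ norms of $\cZ g$, over all products $\cZ$ of at most $l$ of these fields. The following three facts hold uniformly in $\lambda$.
\begin{itemize}
\item Each $\cZ\mu_0^\vartheta$ is bounded.
\item The commutator of each field with $\nabla_y$ is $\nabla_y$ times a bounded smooth matrix.
\item $\|g\|_{L^\infty}\lesssim\|g\|_{I+3}$. To see this, use the coordinates $(y,\vartheta+\Phi(y))$ near the ring and $(y,\vartheta)$ elsewhere.
\end{itemize}
Put $l_0=2I+8$ and $N=l_0+10$. For $l\le l_0$ and $\cZ$ of order $l$, we then have $\|gg'\|_l\lesssim\|g\|_{l_0}\|g'\|_l$ and $\|[\cZ,g]g'\|_0\lesssim\|g\|_{l_0}\|g'\|_{l-1}$.

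Suppose that $\|F-\mathrm{Id}\|_{l_0}+\|X-y\|_{l_0}\le R$. In Eulerian variables, $\pi=\Delta^{-1}\dv\dv(\mu Su-u\otimes u)$. This is a combination of the identity and of the Beurling transform $\partial_{\bar z}\phi\mapsto\partial_z\phi$, which is an isometry on $L^2$. In Lagrangian variables, $\partial_{\bar z}$ and $\partial_z$ are first-order operators whose coefficients are linear in $F$. Commuting them with $\cZ$ and arguing by induction on $l$, we get
\[
\|\pi\|_l\le C_R\bigl(\|\nabla_yv\|_l+\|v\|_{l_0}^2\bigr),\qquad l\le l_0 .
\]

Apply $\cZ$, of order $l$, to \eqref{lag} and test with $\cZ v$. Korn's inequality gives coercivity. The highest pressure term is $\int\cZ\pi\,(\cof F:\nabla_y\cZ v)$. By the constraint in \eqref{lag}, its second factor is bounded in $L^2$ by $C_R\|\nabla_yv\|_{l-1}$. All remaining terms from $\mathcal P$ are commutators. Thus
\[
\frac d{dt}\sum_{\cZ}\|\cZ v\|_0^2+c_R\|\nabla_yv\|_l^2\le C_R\bigl(\|\nabla_yv\|_{l-1}^2+1+\|v\|_{l_0}^4+\|f\|_{H^N}\|v\|_{l_0}\bigr),
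\]
where the sum is over orders at most $l$, and the first term on the right is absent for $l=0$. We add these inequalities, with weights which decrease rapidly in $l$, and use $\partial_tF=\nabla_yv$.

This bounds $(v,F-\mathrm{Id},X-y)$ in $L^\infty_t\|\cdot\|_{l_0}$ and $(\nabla_yv,\pi)$ in $L^2_t\|\cdot\|_{l_0}$, on a time interval. The length of the interval and the bounds depend only on $B$ and on the norm of $(v,F-\mathrm{Id},X-y)$ at its starting point. At order $l_0+1$, the same computation is linear in the highest norms, with coefficients integrable in time. So these norms also remain bounded on that interval. In particular $\nabla u\in L^2L^\infty$, and the solutions exist there.

\medskip\noindent\textbf{Step 3: Identification of the limit.}
Take any sequence of admissible $f$ and $T$ along the sequence $\lambda$. After extraction, the times converge and the forces converge weakly. Consider an interval on which the bounds of Step 2 hold.

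Near the ring we use the variables $(y,\vartheta+\Phi(y))$, in which $\nabla_y$ becomes $\nabla_y+|y|^{-1}\sum\lambda_i\mathbf n_i\partial_{\vartheta_i}$, with $\mathbf n_i$ the initial normals. Along a subsequence, $F$ converges strongly, while $\nabla_yv$ and $\pi$ converge weakly. So we can pass to the limit in $\mathcal P$.

We now divide the identities $\nabla_yX=F$, $\operatorname{curl}F=0$ and \eqref{lag} by $\lambda_I$ and pass to the limit. Then we average them over $\vartheta_I$, divide by $\lambda_{I-1}$ and pass to the limit, and so on. Let $F_i,\mathcal P_i$ be the averages of the limits over $\vartheta_{i+1},\dots,\vartheta_I$. We find that the limits of $X$ and $v$ do not depend on $\vartheta$, and that
\[
\partial_{\vartheta_i}(F_i\mathbf n_i^\perp)=0,\qquad\partial_{\vartheta_i}(\mathcal P_i\mathbf n_i)=0,\qquad F_0=\nabla X,\qquad\partial_tv=\dv\mathcal P_0+f\circ X .
\]
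Away from the ring, the derivatives $\sum\lambda_ic_i\partial_{\vartheta_i}$ and $\sum\lambda_id_i\partial_{\vartheta_i}$ are controlled by our fields. The same argument shows that the limits are independent of $\vartheta$ there.

The first relation says that the image of the tangent vector is common to all layers of level $i$. The second says that the traction is common to them. They imply that $\det F_i=1$, and that $\partial_tF_iF_i^{-1}$ and $\mathcal P_iF_i^T$ are averaged from one level to the next. These are the rules \eqref{lam} and \eqref{angle} for the profile $\mathfrak m$. By uniqueness, the limit is the effective solution of Step 1 for the limiting force.

\medskip\noindent\textbf{Step 4: Continuation.}
The convergence of $v$ is strong in $L^2_{\rm loc}$. Indeed, its oscillation in $\vartheta$ tends to zero, and its mean is weakly equicontinuous in time by \eqref{lag}. The local energy inequality shows that the $L^2$ norms outside a large disc are uniformly small. Interpolating with the bounds of order $l_0+1$, we see that at almost every time, along a subsequence, $(v,F,X)$ approaches the limit in $\|\cdot\|_{l_0}$.

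The norm of the limit is bounded on the whole interval of existence, in terms of $B$ and $\mathfrak m$ only. We may therefore restart Step 2 with a time step of fixed length. After finitely many steps, the bounds and the convergence hold on $[0,T]$. By the Sobolev inequality, they are uniform in $\vartheta$ and hold in particular for $\vartheta=0$.

The effective solutions for the forces in the sequence converge to the same limit, by compactness and uniqueness. Since the sequence of forces and times was arbitrary, the conclusion of Proposition \ref{PR} holds for $\mu_0^0$ once $\lambda$ is far enough along the sequence. \qed

\end{document}
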